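\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathtools,booktabs}
\usepackage[round]{natbib}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\KL}[2]{\mathsf{KL}(#1\,\|\,#2)}
\newcommand{\best}[1]{#1_\tau^\star}
\newcommand{\Gap}{\mathsf{DualGap}}
\newcommand{\out}{\mathsf{out}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Optimal Policy Extragradient Methods for Matrix Games:\\ Superlinear Convergence and Tight Query Complexity}
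\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines, up to constant factors, how many first-order queries a deterministic algorithm needs to compute an equilibrium of a large zero-sum matrix game, with or without entropy regularization. For an $m\times n$ game with payoffs in $[-1,1]$ and regularization parameter $1/\kappa$, the extragradient methods of Cen, Wei and Chi find the quantal response equilibrium (QRE) at a linear rate, using about $\kappa\log(1/\epsilon)$ queries. We develop a quasi-Newton extragradient method that uses the same oracle and converges at a dimension-free \emph{superlinear} rate. Its query complexity is
\[
O\left(\kappa^{2/3}\min\{\kappa,\log(mn)\}^{1/3}+\frac{\log(1/\epsilon)}{\log\big(1+(\kappa^{-2}\log(1/\epsilon))^{1/3}\big)}\right),
\]
where the second term is of order $(\kappa\log(1/\epsilon))^{2/3}$ as long as $\log(1/\epsilon)\le\kappa^2$. Without regularization, the method finds an $\epsilon$-approximate Nash equilibrium with $O(\epsilon^{-2/3}\log(mn))$ queries. We prove that both bounds are optimal among deterministic algorithms for square games whose dimension exceeds a polynomial threshold. For Nash equilibria, this closes the polylogarithmic gap between the upper bound of Karmarkar, O'Carroll and Sidford and the lower bound of Kornowski and Shamir.
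\end{abstract}

\noindent\textbf{Keywords:} matrix game, entropy regularization, extragradient methods, quasi-Newton methods, superlinear convergence, query complexity

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Two-player zero-sum matrix games are a building block of game theory, linear programming and competitive reinforcement learning. When the action spaces are large, algorithms usually see the payoff matrix only through first-order information: they propose a pair of policies, and observe the expected payoff of each action against the opposing policy.

In this paper, we ask how many such queries it takes to find an equilibrium. We consider both the Nash equilibrium (NE) and its entropy-regularized counterpart, the quantal response equilibrium (QRE) of \citet{mckelvey}. Throughout, the payoff matrix has size $m\times n$ and entries in $[-1,1]$, the regularization parameter is $\tau\le1$, and $\kappa=1/\tau$.

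\subsection{Query complexity of competitive games}

For the QRE, the benchmark is the main theorem of \citet{cen}. It shows that two extragradient methods, Predictive Update (PU) and Optimistic Multiplicative Weights Update (OMWU), converge in Kullback--Leibler (KL) divergence at the rate $(1-\Omega(1/\kappa))^t$. Hence $O(\kappa\log(\log(mn)/\epsilon))$ queries give accuracy $\epsilon$.

For the NE, the classical bound is $O(\log(mn)/\epsilon)$ \citep{nemirovski,nesterov}. Karmarkar, O'Carroll and Sidford reduced it to $\widetilde O(\epsilon^{-8/9})$ and then to $\widetilde O(\epsilon^{-2/3})$ \citep{kos25,kos26}, where the tilde hides polylogarithmic factors in $m$, $n$ and $1/\epsilon$. \citet{ks} proved a lower bound of $\widetilde\Omega(\epsilon^{-2/3})$ for deterministic algorithms, and \citet{tsuchiya} proved a lower bound of $\Omega(\log\min\{m,n\})$ at constant accuracy.

These results suggest that $\kappa$ can be replaced by $\kappa^{2/3}$ for the QRE, up to logarithms. They do not say whether linear convergence is the best possible dimension-free behavior, because that question concerns precisely the factor $\log(1/\epsilon)$. They also leave open the joint dependence on dimension and accuracy for the NE.

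\subsection{Our contributions}

We settle both questions for deterministic algorithms. Table~\ref{tab} compares our results with prior work.

\begin{itemize}
\item \emph{Dimension-free superlinear convergence to the QRE.} We propose the Quasi-Newton Predictive Update (QPU) method, which makes two queries per iteration. After a burn-in of $O(\kappa^{2/3}\min\{\kappa,\log(mn)\}^{1/3})$ iterations, another $2k$ iterations bring the error down to
\[
O\big((1+c\sqrt k/\kappa)^{-k}\big)
\]
for a universal constant $c>0$ (Theorem~\ref{thm:main}). For $k\le\kappa^2$, this replaces the rate $\exp(-\Omega(k/\kappa))$ of \citet{cen} by $\exp(-\Omega(k^{3/2}/\kappa))$.

\item \emph{Convergence to an $\epsilon$-NE with a single logarithm.} With $\tau=0$, the same method attains a duality gap of $O((\log(mn)/t)^{3/2})$ at every iteration $t$. It therefore needs $O(\epsilon^{-2/3}\log(mn))$ queries (Theorem~\ref{thm:ne}).

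\item \emph{Matching lower bounds.} For $n\times n$ games with $n$ above a polynomial threshold, no deterministic algorithm improves on either query bound by more than a constant factor (Theorems~\ref{thm:ne-lower} and~\ref{thm:qre-lower}).
\end{itemize}

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|l|l}
\toprule
Equilibrium & Reference & Number of queries\\
\midrule
$\epsilon$-QRE & \citet{cen} & $O\big(\kappa\log(\log(n)/\epsilon)\big)$\\
 & \textbf{this work} & $\Theta\big(\kappa^{2/3}\log^{1/3}n+(\kappa\log(1/\epsilon))^{2/3}\big)$\\
\midrule
$\epsilon$-NE & \citet{nemirovski,nesterov} & $O(\epsilon^{-1}\log n)$\\
 & \citet{kos26} & $O\big(\epsilon^{-2/3}\,\mathrm{polylog}(n,1/\epsilon)\big)$\\
 & \citet{ks} & $\Omega\big(\epsilon^{-2/3}/\mathrm{polylog}(n,1/\epsilon)\big)$\\
 & \citet{tsuchiya} & $\Omega(\log n)$\\
 & \textbf{this work} & $\Theta(\epsilon^{-2/3}\log n)$\\
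\bottomrule
\end{tabular}
\caption{Deterministic query complexity of $n\times n$ games. Our QRE bound is displayed for $\log n\le\kappa$ and $\log(1/\epsilon)\le\kappa^2$; Corollary~\ref{cor} gives the general form. Our lower bounds assume $n\ge(\kappa\log(1/\epsilon))^6$ for the QRE and $n\ge\epsilon^{-3}$ for the NE.}
\label{tab}
\end{table}

The improvements concern the number of queries. Unlike PU and OMWU, our method is centralized: it stores a model of the payoff matrix and solves auxiliary problems involving this model exactly. We claim no gain in running time or memory.

\subsection{Related works}

\paragraph{Entropy regularization in games.} We adopt the problem formulation, the oracle and the two-step predictive structure of \citet{cen}. \citet{sokota} give another linearly convergent method for the QRE. To our knowledge, neither a dimension-free superlinear rate nor a matching lower bound was previously known for this problem. Our one-step analysis is that of mirror prox \citep{nemirovski}, with the additional proximal term used for strongly monotone problems, as in \citet{carmon}.

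\paragraph{Learning the matrix while solving the game.} The closest algorithms are those of \citet{kos25,kos26}. We borrow their central idea: a query either makes progress toward the equilibrium or improves a model of the payoff matrix in a locally weighted Frobenius norm. They handle the change of the local norm with an outer proximal loop, a bisection search and a dyadic decomposition. Our new ingredient is an adaptively shifted entropy, whose potential pays for all changes of the norm with only a constant-factor loss.

Least-change secant updates go back to \citet{broyden}. \citet{jiang} combine Jacobian learning with extragradient steps and obtain global superlinear rates that depend on the dimension. Dimension-free superlinear convergence is classical for conjugate gradients on compact perturbations of the identity \citep{winther}. Entropies with a fixed shift appear in online algorithms \citep{buchbinder}, and weights that dominate past iterates appear in expert tracking \citep{bousquet,cesa}.

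\paragraph{Lower bounds.} Our adversaries reveal a chain of rank-one matrices one link at a time, following \citet{ks}. We also use two recent devices. One is the nested action sets and multiplicatively updated comparator of \citet{tsuchiya}. The other is the choice of bounded, block-supported vectors from a polytope, used by \citet{dk} for packing and covering programs. What is new is a composition in which the factors $\epsilon^{-2/3}$ and $\log n$ multiply, and a chain whose QRE can be prescribed to high precision. For randomized algorithms, \citet{wu} give a lower bound of $\widetilde\Omega(\epsilon^{-2/3})$ for the NE.

\subsection{Notation}
We write $\Delta_n$ for the probability simplex on $[n]=\{1,\dots,n\}$, $\cH$ for the Shannon entropy, $\one$ for the all-one vector and $\odot$ for the entrywise product. Scalar functions, maxima and inequalities act on vectors entrywise, and $\mathsf{softmax}(x)=\exp(x)/\norm{\exp(x)}_1$. For a matrix, $\norm{A}_\infty=\max_{i,j}|A_{ij}|$. A vector $x\in\mathbb R^{m+n}$ has two \emph{blocks} $x_\mu\in\mathbb R^m$ and $x_\nu\in\mathbb R^n$. The KL divergence between two policy pairs is the sum of the divergences of their blocks. The symbols $O$, $\Omega$ and $\Theta$ hide only universal constants, which we do not optimize.

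\section{Superlinear convergence for entropy-regularized matrix games}
\label{sec:upper}

This section presents the algorithm and its guarantees. The proofs are in Appendix~\ref{app:upper}.

\subsection{Background and problem formulation}

\paragraph{Entropy-regularized matrix game.} Let $m,n\ge2$, $\cZ=\Delta_m\times\Delta_n$, $\norm A_\infty\le1$ and $0\le\tau\le1$. We study
\begin{equation}\label{eq:game}
\max_{\mu\in\Delta_m}\min_{\nu\in\Delta_n}\ f_\tau(\mu,\nu):=\mu^\top A\nu+\tau\cH(\mu)-\tau\cH(\nu).
\end{equation}
Other payoff ranges reduce to this one by scaling, with $\kappa=\norm A_\infty/\tau$. The duality gap of $\zeta=(\mu,\nu)\in\cZ$ is
\[
\Gap_\tau(\zeta)=\max_{\mu'\in\Delta_m}f_\tau(\mu',\nu)-\min_{\nu'\in\Delta_n}f_\tau(\mu,\nu').
\]
It bounds the distance from $f_\tau(\zeta)$ to the value of the game. We call $\zeta$ an $\epsilon$-NE if $\Gap_0(\zeta)\le\epsilon$.

For a matrix $B$, define the linear map $F_B(x)=(-Bx_\nu,\,B^\top x_\mu)$, which satisfies $\ip{F_B(x),x}=0$. When $\tau>0$, problem \eqref{eq:game} has a unique solution $\best\zeta=(\best\mu,\best\nu)$, the QRE. It is the fixed point of the logit response
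\[
\mathsf{LR}(\zeta)=\big(\mathsf{softmax}(A\nu/\tau),\ \mathsf{softmax}(-A^\top\mu/\tau)\big).
\]
Thus $F_A(\best\zeta)+\tau\log\best\zeta$ is constant on each block. Subtracting this vector shows that every positive $\zeta\in\cZ$ obeys
\begin{equation}\label{eq:monotone}
\ip{F_A(\zeta)+\tau\log\zeta,\ \zeta-\best\zeta}=\tau\KL{\zeta}{\best\zeta}+\tau\KL{\best\zeta}{\zeta}.
\end{equation}

\paragraph{Goal.} We want to solve \eqref{eq:game} with as few calls as possible to the oracle used by \citet{cen}.

\begin{definition}[First-order oracle]
A query at $\zeta=(\mu,\nu)$ returns $A\nu$ and $A^\top\mu$, or equivalently $F_A(\zeta)$.
\end{definition}

Our algorithm queries only points of $\cZ$. Our lower bounds allow arbitrary real query vectors and unlimited computation between queries.

\subsection{Proposed extragradient method: QPU}

\paragraph{Motivation: predicting with a learned model.} \citet{cen} derive PU as an approximation of an implicit update. The learning rate of PU is bounded by a constant because its prediction ignores the opponent's simultaneous move. A model $B\approx A$ lets us anticipate that move. Near $(\mu,\nu)$, the relevant squared error of the model is $\sum_{i,j}\mu_i\nu_j(A-B)_{ij}^2$, which is $O(1)$ in every dimension. Informally, a failed prediction at learning rate $\eta$ lets us reduce this error by about $\eta^{-2}$ \citep{kos25}. One may therefore hope for learning rates of order $\sqrt t$.

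The difficulty is that the weights $\mu_i\nu_j$ keep changing, which exposes entries of $A$ that have not been learned. We replace them by weights that dominate the current policies and change as little as possible, and we build the same weights into the proximal term.

\paragraph{Shifted entropy.} A \emph{shift} is a positive vector $w\in\mathbb R^{m+n}$ each of whose blocks sums to $15$. For $x,y\in\cZ$ and $E\in\mathbb R^{m\times n}$, let
\begin{gather*}
D_w(x,y)=\sum_i(x_i+w_i)\log\frac{x_i+w_i}{y_i+w_i},\qquad
h_w(x,y)=\big\|\sqrt{x+w}-\sqrt{y+w}\big\|_2,\\
\norm E_w^2=\sum_{i,j}w_{\mu,i}\,w_{\nu,j}\,E_{ij}^2.
\end{gather*}
On $\cZ$, the function $D_w$ is the Bregman divergence of $x\mapsto\sum_i(x_i+w_i)\log(x_i+w_i)$. We use the same notation for a single block. When the policies move to $\zeta=(\mu,\nu)$, the shift is replaced by
\begin{equation}\label{eq:shift}
\mathsf{Shift}(w,\zeta)=\big(\max\{\theta_\mu w_\mu,\,\mu\},\ \max\{\theta_\nu w_\nu,\,\nu\}\big),
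\end{equation}
where $\theta_\mu,\theta_\nu\in(0,1]$ make each block sum to $15$. They exist because each sum is continuous in $\theta$, equals $1$ at $\theta=0$, and is at least $15$ at $\theta=1$.

\paragraph{Proposed algorithm.} Given policies $\zeta=(\mu,\nu)$, a shift $w$, a model $B$ and $\eta\ge0$, let $\bar\zeta(\eta)$ be the saddle point of
\begin{multline}\label{eq:model}
\max_{\mu'\in\Delta_m}\min_{\nu'\in\Delta_n}\ \eta\Big[\mu'^\top A\nu+\mu^\top A\nu'+(\mu'-\mu)^\top B(\nu'-\nu)+\tau\cH(\mu')-\tau\cH(\nu')\Big]\\
-D_{w_\mu}(\mu',\mu)+D_{w_\nu}(\nu',\nu).
\end{multline}
This problem involves $A$ only through $F_A(\zeta)$. Its objective is jointly continuous and strictly concave-convex on a compact set. Hence $\bar\zeta(\eta)$ is unique and continuous in $\eta$, with $\bar\zeta(0)=\zeta$. It is positive when $\eta\tau>0$, since the entropy has infinite slope at the boundary.

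Algorithm~\ref{alg} uses $\bar\zeta(\eta)$ as its prediction. Variables that are not reassigned in an iteration keep their values, and the term $\tau\log\bar\zeta$ is omitted when $\tau=0$.

\begin{algorithm}[t]
\DontPrintSemicolon
\textbf{initialization:} positive $\zeta^{(0)}=\hat\zeta^{(0)}\in\cZ$, $w^{(0)}=15\zeta^{(0)}$, $B^{(0)}=0$, $\lambda_0=1/256$.\;
\For{$t=0,1,2,\dots$}{
Write $(\zeta,w,B)=(\zeta^{(t)},w^{(t)},B^{(t)})$ and query $F_A(\zeta)$.\;
Let $\eta_t$ be the largest $\eta\in[0,\lambda_t]$ with $h_w(\bar\zeta(\eta),\zeta)\le1/(128\lambda_t)$.\;
Set $\bar\zeta=\bar\zeta^{(t)}=\bar\zeta(\eta_t)$ and $\alpha_t=\eta_t\tau/2$. Query $F_A(\bar\zeta)$ and compute
\[
\zeta^+=\arg\min_{x\in\cZ}\ \eta_t\ip{F_A(\bar\zeta)+\tau\log\bar\zeta,\,x}+D_w(x,\zeta)+\alpha_tD_w(x,\bar\zeta).
\]

\eIf{$\eta_t\ip{F_{A-B}(\bar\zeta-\zeta),\,\bar\zeta-\zeta^+}\le\frac12D_w(\bar\zeta,\zeta)+D_w(\zeta^+,\bar\zeta)$}{
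\emph{Accept:} $\zeta^{(t+1)}=\zeta^+$, $\ w^{(t+1)}=\mathsf{Shift}(w,\zeta^+)$, $\ \hat\zeta^{(t+1)}=(\hat\zeta^{(t)}+\alpha_t\bar\zeta)/(1+\alpha_t)$.\;
}{
\emph{Reject:} let $B^{(t+1)}$ minimize $\norm{B'-B}_w$ over all $B'$ with $\norm{B'}_\infty\le1$ and $F_{B'}(\bar\zeta-\zeta)=F_A(\bar\zeta-\zeta)$.\;
}
Call the iteration \emph{full} if it is accepted and $\eta_t=\lambda_t$. Set $\lambda_{t+1}=2\lambda_t$ if it is full, and $\lambda_{t+1}=\lambda_t/2$ otherwise.\;
}
\caption{The QPU method}
\label{alg}
\end{algorithm}

\begin{remark}
By linearity, $F_A(\bar\zeta-\zeta)$ is known from the two queries, so the test and the model update need no further access to $A$. The model update is feasible because $A$ satisfies its constraints. The algorithm needs neither a target accuracy nor a time horizon.
\end{remark}

\subsection{Superlinear convergence guarantees}

Our main theorem covers the last iterate $\zeta^{(t)}$, its logit response, and the moving average $\hat\zeta^{(t)}$.

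\begin{theorem}[Superlinear convergence of QPU]\label{thm:main}
There are universal constants $C,c>0$ with the following property. Let $\norm A_\infty\le1$, $0<\tau\le1$ and $\kappa=1/\tau$, and set
\[
T_0=C\kappa^{2/3}\big(1+\KL{\best\zeta}{\zeta^{(0)}}\big)^{1/3},\qquad
\delta_k=C\Big(1+\frac{c\sqrt k}{\kappa}\Big)^{-k}.
\]
For all integers $k\ge1$ and $t\ge T_0+2k$, Algorithm~\ref{alg} satisfies the following.
\begin{subequations}
\begin{itemize}
\item \textbf{Convergence of policies in $\ell_1$ distance and KL divergence:}
\begin{equation}\label{eq:main-a}
\max\Big\{\norm{\zeta^{(t)}-\best\zeta}_1^2,\ \KL{\best\zeta}{\hat\zeta^{(t)}}\Big\}\le\delta_k.
\end{equation}
\item \textbf{Convergence of entrywise log-ratios and of the duality gap:}
\begin{equation}\label{eq:main-b}
\Big\|\log\frac{\mathsf{LR}(\zeta^{(t)})}{\best\zeta}\Big\|_\infty\le2\kappa\sqrt{\delta_k},\qquad
\Gap_\tau\big(\mathsf{LR}(\zeta^{(t)})\big)\le\kappa^3\delta_k.
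\end{equation}
\end{itemize}
\end{subequations}
\end{theorem}

To turn this rate into a query bound, define
\[
\cT(\kappa,\epsilon)=\frac{\log(1/\epsilon)}{\log\big(1+(\kappa^{-2}\log(1/\epsilon))^{1/3}\big)}.
\]

\begin{corollary}\label{cor}
Let $0<\epsilon\le1/2$ and let $\zeta^{(0)}$ be uniform. The left-hand side of \eqref{eq:main-a} is at most $\epsilon$ after
\[
O\big(\kappa^{2/3}\min\{\kappa,\log(mn)\}^{1/3}+\cT(\kappa,\epsilon)\big)
\]
queries.
\end{corollary}

We highlight three consequences.
\begin{itemize}
\item \textbf{Sublinear dependence on $\log(1/\epsilon)$.} Write $L=\log(1/\epsilon)$. Then $\cT(\kappa,\epsilon)=\Theta((\kappa L)^{2/3})$ for $L\le\kappa^2$, and $\cT(\kappa,\epsilon)=\Theta(L/\log(1+L/\kappa^2))$ for $L\ge\kappa^2$. The total is always $O(\kappa L)$, so it is never of larger order than the bound of \citet{cen}.
\item \textbf{Role of the dimension.} The dimension enters only through the burn-in $T_0$, and $\delta_k$ does not depend on it.
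\item \textbf{Other error metrics.} The prefactors in \eqref{eq:main-b} add $O(\log\kappa)$ to $L$. Thus the log-ratio, the duality gap and the error in the game value all converge superlinearly, without any averaging.
\end{itemize}

\paragraph{Convergence to approximate NE.} The algorithm also applies directly to the unregularized game.

\begin{theorem}\label{thm:ne}
Run Algorithm~\ref{alg} with $\tau=0$ from the uniform policies. For $t\ge1$, let $\zeta_{\mathsf{avg}}^{(t)}$ be the average of $\bar\zeta^{(s)}$ over the accepted iterations $s<t$, with weights proportional to $\eta_s$. Then
\[
\Gap_0\big(\zeta^{(t)}_{\mathsf{avg}}\big)=O\Big(\big(\log(mn)/t\big)^{3/2}\Big).
\]
In particular, for $0<\epsilon\le1$, an $\epsilon$-NE is found with $O(\epsilon^{-2/3}\log(mn))$ queries.
\end{theorem}

\begin{remark}
A last-iterate guarantee follows by smoothing, as in \citet{cen}. For $\epsilon\le1/2$, take $\tau=\epsilon/(2\log(mn))$, so that the QRE is an $(\epsilon/2)$-NE. Since $\Gap_0$ is $1$-Lipschitz in the $\ell_1$ norm, Corollary~\ref{cor} shows that $\zeta^{(t)}$ is an $\epsilon$-NE after $O\big(\epsilon^{-2/3}[\log(mn)+(\log(mn)\log(1/\epsilon))^{2/3}]\big)$ queries. The NE need not be unique.
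\end{remark}

\section{Matching lower bounds}
\label{sec:lower}

We now show that both query bounds are optimal. In this section an algorithm is deterministic, knows $n$, $\tau$ and $\epsilon$, and must return a pair $\zeta^\out=(\mu^\out,\nu^\out)\in\cZ$ of the required accuracy for every $A\in[-1,1]^{n\times n}$. The proofs are in Appendix~\ref{app:lower}.

\begin{theorem}[Lower bound for the NE]\label{thm:ne-lower}
There is a universal constant $c>0$ such that, for $0<\epsilon\le c$ and $n\ge\epsilon^{-3}$, every algorithm that returns an $\epsilon$-NE makes at least $c\,\epsilon^{-2/3}\log n$ queries in the worst case.
\end{theorem}

\begin{theorem}[Lower bound for the QRE]\label{thm:qre-lower}
There is a universal constant $c>0$ such that the following holds for $\kappa\ge1$, $0<\epsilon\le c$ and $n\ge(\kappa\log(1/\epsilon))^6$. Every algorithm that guarantees $\KL{\best\zeta}{\zeta^\out}\le\epsilon$, or that guarantees $\norm{\zeta^\out-\best\zeta}_1^2\le\epsilon$, makes at least
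\[
c\big(\kappa^{2/3}\min\{\kappa,\log n\}^{1/3}+\cT(\kappa,\epsilon)\big)
\]
queries in the worst case.
\end{theorem}

The theorems rest on two constructions.
\begin{itemize}
\item \textbf{Nested chains.} The adversary builds a chain of about $\epsilon^{-2/3}$ low-rank links. The last link identifies a constant fraction of the actions as the good ones. A hidden correction erases all payoffs among these actions, so that a new chain can be started on them. This can be repeated about $\log n$ times, and it yields Theorem~\ref{thm:ne-lower} and the first term of Theorem~\ref{thm:qre-lower}.
\item \textbf{A chain with a prescribed QRE.} The adversary fixes geometrically decaying logits in advance and solves for the coefficients of the chain that produce them. The unseen end of the chain then carries a known share of the QRE. This yields the term $\cT(\kappa,\epsilon)$.
\end{itemize}

\section{Conclusions}

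An extragradient method that learns the payoff matrix under an adaptively shifted entropy converges to the QRE at a dimension-free superlinear rate. Together with matching lower bounds, this determines the deterministic query complexity of the QRE and of the NE in large square games, up to constant factors.

Several questions remain. Do the same lower bounds hold for randomized algorithms? What is the exact complexity when $\log m$ and $\log n$ have different orders, or when $n$ is below our thresholds? Can the rates be attained by natural decentralized dynamics, or with little computation per query?

\appendix

\section{Analysis of the QPU method}
\label{app:upper}

The algorithm maintains $w^{(t)}\ge\zeta^{(t)}$ and $\norm{B^{(t)}}_\infty\le1$. By continuity of $\bar\zeta(\cdot)$, we have $\eta_t>0$, and
\begin{equation}\label{eq:short}
h_{w^{(t)}}(\bar\zeta^{(t)},\zeta^{(t)})=\frac1{128\lambda_t}\qquad\text{whenever }\eta_t<\lambda_t.
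\end{equation}
We drop the index $t$ when discussing a single iteration. The analysis uses five lemmas, which are proved in Appendix~\ref{app:aux}. The first collects properties of the shifted divergence.

\begin{lemma}\label{lem:basic}
For every shift $w$ and all $x,y\in\cZ$,
\[
\tfrac1{128}\norm{x-y}_1^2\le h_w(x,y)^2\le D_w(x,y)\le\KL xy\qquad\text{and}\qquad h_w(x,y)\le2.
\]
If $w'$ is a shift with $w'\ge e^{-\sigma}w$ for some $\sigma\ge0$, then $D_{w'}(x,y)\le e^\sigma D_w(x,y)$.
\end{lemma}

The second is the extragradient inequality.

\begin{lemma}\label{lem:step}
In an accepted iteration, every $u\in\cZ$ satisfies
\begin{equation}\label{eq:step}
\eta\ip{F_A(\bar\zeta)+\tau\log\bar\zeta,\,\bar\zeta-u}\le D_w(u,\zeta)+\alpha D_w(u,\bar\zeta)-(1+\alpha)D_w(u,\zeta^+)-\tfrac12D_w(\bar\zeta,\zeta).
\end{equation}
If $\tau>0$, then
\begin{equation}\label{eq:contract}
\alpha\KL{\best\zeta}{\bar\zeta}+(1+\alpha)D_w(\best\zeta,\zeta^+)+\tfrac12D_w(\bar\zeta,\zeta)\le D_w(\best\zeta,\zeta).
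\end{equation}
\end{lemma}

The third shows that a rejection forces a large change of the model.

\begin{lemma}\label{lem:model}
If $\lambda_t=1/256$, then iteration $t$ is full. If iteration $t$ is rejected, then $\norm{B^{(t+1)}-B^{(t)}}_{w^{(t)}}>1/(16\lambda_t)$.
\end{lemma}

The fourth is the key to the analysis: changing the shift \emph{decreases} a potential that stays within a constant of $D_w$. For $u,\zeta\in\cZ$, define
\begin{equation}\label{eq:potential}
\Psi(u;\zeta,w)=D_w(u,\zeta)+8-\sum_i\big[(u_i+w_i)\log(u_i+w_i)-u_i\log u_i-w_i\log w_i\big].
\end{equation}
Note that $\Psi(u;\zeta,w)-D_w(u,\zeta)$ does not depend on $\zeta$.

\begin{lemma}\label{lem:shift}
For all $u,\zeta\in\cZ$ and every shift $w$, we have $D_w(u,\zeta)\le\Psi(u;\zeta,w)\le D_w(u,\zeta)+8$. Moreover, with $\theta_\mu,\theta_\nu$ as in \eqref{eq:shift},
\[
\Psi\big(u;\zeta,\mathsf{Shift}(w,\zeta)\big)\le\Psi(u;\zeta,w)-\log\frac1{\theta_\mu\theta_\nu}.
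\]
\end{lemma}

Write $\Psi_t(u)=\Psi(u;\zeta^{(t)},w^{(t)})$. Let $\sigma_t=\log(1/(\theta_\mu\theta_\nu))$ if iteration $t$ is accepted, and $\sigma_t=0$ otherwise. The last lemma shows that the learning rates must grow.

\begin{lemma}\label{lem:budget}
For every $t$, at least half of the first $t$ iterations are full. Moreover, let $\zeta^\star$ be a saddle point of \eqref{eq:game} and let $C_0=2^{22}$. For every $t_0\ge0$,
\[
\sum_{t\ge t_0}\sigma_t\le\Psi_{t_0}(\zeta^\star),\qquad
\sum_{t\ge t_0,\ t\text{ full}}\eta_t^{-2}\le C_0\big(1+\Psi_{t_0}(\zeta^\star)\big).
\]
\end{lemma}

We will use the second bound through Jensen's inequality. The functions $x\mapsto x^{-1/2}$ and $x\mapsto\log(1+\frac\tau2x^{-1/2})$ are convex and nonincreasing. Hence any $k$ iterations with $\sum\eta_t^{-2}\le R$ satisfy
\begin{equation}\label{eq:jensen}
\sum\eta_t\ge\frac{k^{3/2}}{\sqrt R},\qquad
\prod(1+\alpha_t)\ge\Big(1+\frac\tau2\sqrt{\frac kR}\Big)^k\ge1+\frac{\tau k^{3/2}}{2\sqrt R}.
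\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Step 1: two recursions.} Define
\[
V_t=\KL{\best\zeta}{\hat\zeta^{(t)}}+D_{w^{(t)}}(\best\zeta,\zeta^{(t)}),\qquad
U_t=\KL{\best\zeta}{\hat\zeta^{(t)}}+\Psi_t(\best\zeta).
\]
Lemma~\ref{lem:shift} gives $V_t\le U_t\le V_t+8$. Neither quantity changes in a rejected iteration. In an accepted iteration, convexity of the KL divergence and \eqref{eq:contract} give
\[
V_t':=\KL{\best\zeta}{\hat\zeta^{(t+1)}}+D_{w^{(t)}}(\best\zeta,\zeta^{(t+1)})\le\frac{V_t}{1+\alpha_t}.
\]
Since $w^{(t+1)}\ge e^{-\sigma_t}w^{(t)}$, Lemma~\ref{lem:basic} yields $V_{t+1}\le e^{\sigma_t}V_t'$. Lemma~\ref{lem:shift} yields
\[
U_{t+1}\le U_t-(V_t-V_t')\le U_t-\frac{\alpha_t}{1+\alpha_t}(U_t-8).
\]
Every accepted iteration therefore satisfies
\begin{equation}\label{eq:rec}
U_{t+1}-8\le\frac{U_t-8}{1+\alpha_t},\qquad V_{t+1}\le\frac{e^{\sigma_t}V_t}{1+\alpha_t}.
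\end{equation}

\paragraph{Step 2: the burn-in.} Let $J=\lceil\log_2(2+2\KL{\best\zeta}{\zeta^{(0)}})\rceil$. Lemmas~\ref{lem:basic} and~\ref{lem:shift} give $U_0-8\le2^J$.

Suppose that $U_{t_0}-8\le2^j$ for some $j\ge1$. By Lemma~\ref{lem:budget}, the full iterations from $t_0$ onward obey $\sum\eta_t^{-2}\le C_0(9+2^j)\le6C_02^j$. By \eqref{eq:jensen} and \eqref{eq:rec}, we have $U_t-8\le2^{j-1}$ after another
\[
k_j=\big\lceil(24C_02^j\kappa^2)^{1/3}\big\rceil
\]
full iterations. Now $\sum_{j=1}^Jk_j=O(\kappa^{2/3}2^{J/3})$, which is at most $T_0/2$ when $C$ is large. Hence there is a time $t_1$, preceded by at most $T_0/2$ full iterations, at which $U_{t_1}\le9$.

\paragraph{Step 3: the superlinear phase.} By Lemma~\ref{lem:budget}, we have $\sum_{s\ge t_1}\sigma_s\le9$, and the full iterations from $t_1$ onward obey $\sum\eta_s^{-2}\le10C_0$. If $t\ge T_0+2k$, then at least $T_0/2+k$ of the first $t$ iterations are full, so at least $k$ full iterations lie in $[t_1,t)$. Thus \eqref{eq:jensen} and \eqref{eq:rec} give
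\[
V_t\le9e^9\Big(1+\frac{\sqrt k}{2\kappa\sqrt{10C_0}}\Big)^{-k}.
\]
By Lemma~\ref{lem:basic}, the left-hand side of \eqref{eq:main-a} is at most $128V_t$. This proves \eqref{eq:main-a}.

\paragraph{Step 4: log-ratios and the duality gap.} We use two facts from \citet[Lemmas 3 and 4]{cen}. First, if $p=\mathsf{softmax}(x)$ and $q=\mathsf{softmax}(y)$, then $\norm{\log p-\log q}_\infty\le2\norm{x-y}_\infty$ and $\KL pq\le\frac12\norm{x-y}_\infty^2$. Second, every $\zeta\in\cZ$ satisfies
\[
\Gap_\tau(\zeta)\le\tau\KL{\zeta}{\best\zeta}+\tau^{-1}\norm A_\infty^2\KL{\best\zeta}{\zeta}.
\]
The logits of $\mathsf{LR}(\zeta^{(t)})$ and of $\best\zeta=\mathsf{LR}(\best\zeta)$ differ entrywise by at most $\kappa\norm{\nu^{(t)}-\best\nu}_1$ in the first block, and by at most $\kappa\norm{\mu^{(t)}-\best\mu}_1$ in the second. The first fact and \eqref{eq:main-a} give the log-ratio bound, and show that both KL divergences between these pairs are at most $\kappa^2\delta_k/2$. The second fact then bounds the duality gap by $(\tau+\kappa)\kappa^2\delta_k/2\le\kappa^3\delta_k$. \qed

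\subsection{Proof of Corollary~\ref{cor}}

The logits of $\best\zeta$ lie in $[-\kappa,\kappa]$, so $\best\zeta\le e^{2\kappa}\zeta^{(0)}$. Hence $\KL{\best\zeta}{\zeta^{(0)}}\le\min\{4\kappa,\log(mn)\}$, which bounds $T_0$ as required.

Let $L=\log(1/\epsilon)$, $x=(L/\kappa^2)^{1/3}$ and $\cT=\cT(\kappa,\epsilon)=L/\log(1+x)$. The inequalities $x/(1+x)\le\log(1+x)\le x$ imply $x^2\le\cT/\kappa^2\le x^2(1+x)$. Consequently,
\begin{equation}\label{eq:T}
(\kappa L)^{2/3}\le\cT\le(\kappa L)^{2/3}+L,\qquad 1+x\le1+\frac{\sqrt\cT}{\kappa}\le(1+x)^2.
\end{equation}
Take $k=\lceil C'\cT\rceil$ with $C'\ge c^{-2}$. Then $\delta_k\le C(1+x)^{-C'\cT}=C\epsilon^{C'}$. This is at most $\epsilon$ for a large universal constant $C'$, because $\epsilon\le1/2$. \qed

\subsection{Proof of Theorem~\ref{thm:ne}}

Here $\alpha_s=0$ for all $s$. By \eqref{eq:step} and Lemma~\ref{lem:shift}, every accepted iteration $s$ and every $u\in\cZ$ satisfy
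\[
\eta_s\big(u_\mu^\top A\bar\nu^{(s)}-\bar\mu^{(s)\top}Au_\nu\big)=\eta_s\ip{F_A(\bar\zeta^{(s)}),\bar\zeta^{(s)}-u}\le\Psi_s(u)-\Psi_{s+1}(u).
\]
Rejected iterations leave $\Psi_s(u)$ unchanged. Also $\Psi_t(u)\ge0$ and $\Psi_0(u)\le8+\log(mn)$. Summing over $s$ and maximizing over $u$ gives
\[
\Gap_0\big(\zeta^{(t)}_{\mathsf{avg}}\big)\le\frac{8+\log(mn)}{\sum_{s<t,\ s\text{ accepted}}\eta_s}.
\]
By Lemma~\ref{lem:budget} and \eqref{eq:jensen}, the denominator is at least $(t/2)^{3/2}/\sqrt{C_0(9+\log(mn))}$. \qed

\section{Analysis of the lower bounds}
\label{app:lower}

Both adversaries need vectors that are close to sign vectors and satisfy linear constraints exactly. The first part of the next lemma is the standard rounding step of discrepancy theory \citep{beck}. The lemma is proved in Appendix~\ref{app:aux}.

\begin{lemma}\label{lem:sign}
Consider at most $d$ homogeneous linear equations on $\mathbb R^I$, where $I$ is finite.
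\begin{enumerate}
\item[(i)] They have a solution $v\in[-1,1]^I$ with at most $d$ entries in $(-1,1)$.
\item[(ii)] Suppose that one of the equations is $\ip{p,v}=0$, where $p$ is a probability vector with $\sqrt d\,\norm p_2\le\delta\le1/2$. Then they have a solution $v$ with $\norm v_\infty\le2$, $\ip{p,v\odot v}=1$, and
\[
\big\|p\odot\big(e^{\theta v}-(\cosh\theta)\one-(\sinh\theta)v\big)\big\|_1\le2\theta^2\delta\qquad\text{for all }0\le\theta\le1/4.
\]
\end{enumerate}
\end{lemma}

The two constructions are summarized in the following propositions. We first derive the theorems from them.

\begin{prop}[Nested chains]\label{prop:nested}
Let $N,K\ge1$ be integers, $n\ge2^{18}N^4K^48^K$ and $\gamma=1/(1280N^{3/2})$. For every algorithm that makes fewer than $NK$ queries, there are a skew-symmetric $A\in[-1,1]^{n\times n}$, a policy $\pi\in\Delta_n$ with $\norm\pi_\infty\le8^K/n$, and a vector $s\in[-1,1]^n$ such that the output on $A$ satisfies $\ip{s,\nu^\out}=0$, and
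\begin{equation}\label{eq:nested}
\pi^\top A\nu\ge\gamma\big(\tfrac34-\ip{s,\nu}\big)\qquad\text{for all }\nu\in\Delta_n.
\end{equation}
\end{prop}

\begin{prop}[A chain with a prescribed QRE]\label{prop:tail}
There is a universal constant $C_1\ge1$ with the following property. Let $\kappa\ge1$, let $T\ge1$ be an integer, and let $n\ge C_1\kappa^2T^4$. For every algorithm that makes at most $T$ queries, there is $A\in[-1,1]^{n\times n}$ on which
\[
\norm{\mu^\out-\best\mu}_1\ge C_1^{-1}\big(1+C_1\sqrt T/\kappa\big)^{-8T}.
\]
\end{prop}

\subsection{Proof of Theorem~\ref{thm:ne-lower}}

Set $N=\lfloor(2000\epsilon)^{-2/3}\rfloor$ and $K=\lfloor(\log_2n)/63\rfloor$. Both are positive when $c$ is small. We have $2^{18}N^4\le\epsilon^{-8/3}\le n^{8/9}$ and $K^48^K\le2^{7K}\le n^{1/9}$. Hence Proposition~\ref{prop:nested} applies to any algorithm that makes fewer than $NK$ queries. Skew-symmetry gives $(\mu^\out)^\top A\mu^\out=0$, and so
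\[
\Gap_0(\zeta^\out)\ge\pi^\top A\nu^\out-(\mu^\out)^\top A\mu^\out\ge\tfrac34\gamma>\epsilon.
\]
Therefore at least $NK=\Omega(\epsilon^{-2/3}\log n)$ queries are needed. \qed

\subsection{Proof of Theorem~\ref{thm:qre-lower}}

By Pinsker's inequality, either accuracy requirement forces the squared $\ell_1$ error of each block to be at most $2\epsilon$. It suffices to prove the two terms of the bound separately. We use $L$, $x$ and $\cT$ from \eqref{eq:T}.

\paragraph{The term $\cT(\kappa,\epsilon)$.} Let $c'=1/(64C_1^2)$ and $T=\lfloor c'\cT\rfloor$. For small $\epsilon$, \eqref{eq:T} gives $1\le T\le2c'\kappa L$, so that $C_1\kappa^2T^4\le(\kappa L)^6\le n$. By Proposition~\ref{prop:tail} and \eqref{eq:T}, any algorithm with at most $T$ queries has, on some matrix,
\[
\norm{\mu^\out-\best\mu}_1^2\ge C_1^{-2}(1+x)^{-32T}\ge C_1^{-2}e^{-32c'L}\ge C_1^{-2}\sqrt\epsilon.
\]
This exceeds $2\epsilon$ when $\epsilon$ is small.

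\paragraph{The burn-in term.} Let $K=\lfloor\min\{\kappa/15360,\,(\log_2n)/63\}\rfloor$. If $K=0$, the burn-in term is $O(\kappa^{2/3})=O(\cT)$ and we are done. Otherwise let $N=\lfloor(\kappa/(15360K))^{2/3}\rfloor\ge1$. Then $2^{18}N^4\le\kappa^{8/3}\le n^{8/9}$ and $K^48^K\le n^{1/9}$. Hence Proposition~\ref{prop:nested} applies to any algorithm that makes fewer than $NK$ queries.

Since $A$ is skew-symmetric, $f_\tau(\mu,\nu)=-f_\tau(\nu,\mu)$, and the regularized game has value zero. Thus $f_\tau(\pi,\best\nu)\le0$. Using $\cH(\pi)\ge\log(n/8^K)$, we obtain
\[
\pi^\top A\best\nu\le\tau\big(\cH(\best\nu)-\cH(\pi)\big)\le3\tau K\le\gamma/4.
\]
By \eqref{eq:nested}, $\ip{s,\best\nu}\ge1/2$. Since $\ip{s,\nu^\out}=0$, it follows that $\norm{\nu^\out-\best\nu}_1^2\ge1/4>2\epsilon$. Therefore at least $NK=\Omega(\kappa^{2/3}\min\{\kappa,\log n\}^{1/3})$ queries are needed. \qed

\subsection{Proof of Proposition~\ref{prop:nested}}

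For a skew-symmetric matrix, one query amounts to two products $q\mapsto Aq$. Call the vectors $q$ \emph{requests}. We append $\nu^\out$ as a further request, and pad with zero vectors to obtain exactly $M=2NK$ requests. The adversary answers them in $K$ stages of $2N$ requests each. Set
\[
a=\frac1{8N},\qquad b=\frac1{10\sqrt N},\qquad d=4M^2,\qquad \xi=\frac{d\,8^K}{n}\le\frac1{4096M^2}.
\]
Write $x\wedge y=xy^\top-yx^\top$, so that $(x\wedge y)^\top p=\ip{x,p}y-\ip{y,p}x$. For a probability vector $p$, write $\ip{x,y}_p=\sum_ip_ix_iy_i$ and $|x|_p^2=\ip{x,x}_p$.

Stage $k$ produces a skew-symmetric matrix $A_k=A_{k-1}+H_k$, a policy $\pi_k$ with support $S_k\subseteq S_{k-1}$, and a vector $s_k\in[-1,1]^n$. We start from $A_0=0$, $\pi_0=\one/n$, $s_0=\one$ and $S_{-1}=S_0=[n]$, and maintain four invariants.
\begin{enumerate}
\item[(I1)] The vector $s_k$ equals $1$ on $S_k$, vanishes outside $S_{k-1}$, and is orthogonal to all requests of stages $1,\dots,k$.
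\item[(I2)] $\norm{\pi_k}_\infty\le8^k/n$.
\item[(I3)] For $1\le l\le k$, the matrix $H_l$ has rank at most $5N$ and satisfies $\norm{H_l}_\infty\le8$. It vanishes on $S_l\times S_l$ and outside $S_{l-2}\times S_{l-2}$.
\item[(I4)] $\norm{A_k^\top\pi_k-ab(\one-s_k)}_\infty\le50k\xi$.
\end{enumerate}
Since the sets $S_l$ are nested, (I3) shows that any given entry is nonzero in at most two of the matrices $H_l$. Hence
\begin{equation}\label{eq:Ak}
\norm{A_k}_\infty\le16,\qquad\operatorname{rank}A_k\le3M.
\end{equation}
The final matrix will be $A=A_K/16$. We now describe stage $k$, writing $p=\pi_{k-1}$ and $S=S_{k-1}$.

\paragraph{Step 1: building the chain.} Since $\norm p_\infty\le1/(2N)$, we can greedily partition $S$ into $N$ parts of $p$-mass at least $1/(2N)$. Let $e_0=bs_{k-1}$. For $j=1,\dots,2N-1$, define a set $I_j\subseteq S$ as follows. If $j$ is odd, $I_j$ is part number $(j+1)/2$. If $j$ is even,
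\[
I_j=\big\{i\in S:\ |g_j(i)|\le\sqrt{8N}\big\},\qquad\text{where }\ g_j=\sum_{2\le l<j,\ l\text{ even}}\frac{e_l}{|e_l|_p^2}.
\]
On receiving the $j$-th request of the stage, use Lemma~\ref{lem:sign}(i) to choose $e_j\in[-1,1]^n$ supported on $I_j$. We require it to be orthogonal to all requests received so far, and $p$-orthogonal to $\one,e_1,\dots,e_{j-1}$ and to the column space of $A_{k-1}$. These are at most $5M\le d$ equations, so $|e_j|_p^2\ge p(I_j)-\xi$.

For odd $j$, this gives $|e_j|_p^2\ge1/(4N)$. For even $j\ge2$, we claim that $|e_j|_p^2\ge1/2$. Indeed, by induction and orthogonality $|g_j|_p^2\le2N$, and Chebyshev's inequality gives $p(I_j)\ge3/4$. An entry of $g_j$ changes only while its magnitude is at most $\sqrt{8N}$, and then by at most $2$. Hence the complete sum $g_{2N}$ satisfies $\norm{g_{2N}}_\infty\le\sqrt{8N}+2\le5\sqrt N$.

\paragraph{Step 2: tilting the policy.} Define
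\[
p'=p\odot\Big(\one+a\sum_{j\text{ odd}}\frac{e_j}{|e_j|_p^2}+b\,g_{2N}\Big).
\]
The odd-indexed vectors have disjoint supports, so the factor in parentheses lies in $[0,2]$. By orthogonality, $p'$ is a probability vector, and
\begin{equation}\label{eq:stats}
A_{k-1}^\top p'=A_{k-1}^\top p,\qquad
\ip{e_j,p'}=\begin{cases}a,&j\text{ odd},\\ b,&j\text{ even},\end{cases}\qquad 0\le j<2N.
\end{equation}
The case $j=0$ holds because $e_0$ equals $b$ on $S$.

\paragraph{Step 3: choosing the surviving actions.} On receiving the last request of the stage, use Lemma~\ref{lem:sign}(i) to choose $s_k\in[-1,1]^n$ supported on $S$. We require it to be
\begin{itemize}
\item orthogonal to $q$ and to $e_j\odot q$, for all requests $q$ received so far and all $0\le j<2N$;
\item $p'$-orthogonal to $\one,e_1,\dots,e_{2N-1}$ and to the column space of $A_{k-1}$.
\end{itemize}
These are at most $M^2+5M\le d$ equations. Then $p''=p'\odot(\one+s_k)$ is a probability vector that also satisfies \eqref{eq:stats}, and $p''\le4p$. At most $d$ indices with $s_k(i)\ne1$ have positive $p''$-mass, so their total mass is at most $\xi$.

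Let $\pi_k$ be $p''$ conditioned on $\{i:s_k(i)=1\}$. Then $\pi_k\le8p$, so (I1) and (I2) hold. Moreover,
\begin{equation}\label{eq:close}
\norm{\pi_k-p''}_1\le2\xi.
\end{equation}

\paragraph{Step 4: defining the matrix.} Put $e_{2N}=bs_k$ and $\Lambda=\operatorname{diag}(s_k)$. Let
\[
G=\sum_{j=1}^{2N}e_j\wedge e_{j-1}=\sum_{j\text{ odd}}e_j\wedge(e_{j-1}-e_{j+1}).
\]
Let $P$ be the same sum with $e_{2N}$ replaced by $e_0$, which closes the chain into a cycle. Define
\begin{equation}\label{eq:H}
H_k=G-\Lambda P\Lambda=P-\Lambda P\Lambda+b\,(s_k-s_{k-1})\wedge e_{2N-1}.
\end{equation}
The odd-indexed vectors have disjoint supports, so $\norm G_\infty,\norm P_\infty\le4$. The ranks of $G$ and $P$ are at most $2N+1$ and $2N$. All vectors involved vanish outside $S_{k-2}$. On $S_k$ we have $s_k=s_{k-1}=1$, so the last expression in \eqref{eq:H} vanishes on $S_k\times S_k$. This proves (I3).

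Next, \eqref{eq:stats} for $p''$ shows that $P^\top p''$ telescopes to zero. Since $\Lambda\pi_k=\pi_k$ and $\ip{s_k-s_{k-1},\pi_k}=0$,
\[
H_k^\top\pi_k=(\mathrm{Id}-\Lambda)P^\top(\pi_k-p'')+b\ip{e_{2N-1},\pi_k}(s_{k-1}-s_k).
\]
By \eqref{eq:close}, this differs entrywise from $ab(s_{k-1}-s_k)$ by at most $16\xi+4b\xi\le17\xi$. By \eqref{eq:Ak}, \eqref{eq:stats} and \eqref{eq:close}, we also have $\norm{A_{k-1}^\top(\pi_k-p)}_\infty\le32\xi$. Adding these estimates to (I4) for $k-1$ proves (I4) for $k$.

\paragraph{Step 5: answering the requests.} The adversary answers the $j$-th request $q$ of stage $k$ with
\[
\frac1{16}\Big(A_{k-1}+\sum_{l=1}^{j}e_l\wedge e_{l-1}\Big)q,
\]
which uses only vectors that have already been chosen. We check that this equals $Aq$.
\begin{itemize}
\item For $l>j$, both $e_l$ and $e_{l-1}$ are orthogonal to $q$, so $(e_l\wedge e_{l-1})q=0$.
\item In every later stage, all of $e_0,\dots,e_{2N}$ are orthogonal to $q$, so $Gq=0$. For $e_0$, this follows from (I1).
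\item In this stage and every later one, $\ip{e_l,\Lambda q}=0$ for $0\le l<2N$ by Step 3, so $\Lambda P\Lambda q=0$.
\end{itemize}
Thus the algorithm, run on the fixed matrix $A$, makes the same requests and returns the same output.

Finally, take $\pi=\pi_K$ and $s=s_K$. Then $\ip{s,\nu^\out}=0$ by (I1). Since $ab=16\gamma$ and $50K\xi\le50/(16384N^2K)\le ab/4$, invariant (I4) gives \eqref{eq:nested}. \qed

\subsection{Proof of Proposition~\ref{prop:tail}}

Let $N=2T$. Let $(\mu_j,\nu_j)$ be the $j$-th query for $j\le T$, padding with zero queries if necessary. For $T<j\le N$, let $(\mu_j,\nu_j)=\zeta^\out$. Partition $[n]$ into sets $I_1,\dots,I_N$ with $p_j:=|I_j|/n\in[1/(2N),2/N]$. Put $\delta=3N/\sqrt n$, which is at most $1/2$ when $C_1$ is large. The constants in $O(\cdot)$ below do not depend on $C_1$.

\paragraph{Step 1: prescribing the coefficients.} For $1\le j\le N$, define
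\begin{gather*}
r=\Big(1+\frac{144\sqrt N}{\kappa}\Big)^{-1},\qquad\rho=\frac{r^{2N}}4,\qquad
\theta_j=\rho r^{2j-1},\qquad\phi_j=\frac{\rho r^{2j}}{\sqrt N},\\
x_j=\frac{p_j\sinh\theta_j}{\sum_lp_l\cosh\theta_l},\qquad y_j=\tanh\phi_j,\qquad
E_j=\sum_{l=j}^N(\theta_lx_l+\phi_ly_l).
\end{gather*}
With $y_0=1$, set
\[
c_j=\frac{\tau E_j}{x_jy_{j-1}},\qquad c_j'=\frac{\tau(E_j-\theta_jx_j)}{x_jy_j}.
\]
Reading $c_{N+1}x_{N+1}$ as zero, these definitions give
\begin{equation}\label{eq:balance}
c_jy_{j-1}-c_j'y_j=\tau\theta_j,\qquad c_j'x_j-c_{j+1}x_{j+1}=\tau\phi_j.
\end{equation}
Since $\theta_j,\phi_j\le1/4$, we have $\theta_j/(3N)\le x_j\le3\theta_j/N$ and $\phi_j/2\le y_j\le\phi_j$. Summing geometric series then gives
\[
E_j\le\frac{3\theta_j^2}{N(1-r)},\qquad E_j-\theta_jx_j\le\frac{3r^2\theta_j^2}{N(1-r)}.
\]
Also $y_{j-1}\ge\theta_j/(2r\sqrt N)$ and $y_j\ge r\theta_j/(2\sqrt N)$. Therefore
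\[
0\le c_j,\,c_j'\le18\tau\sqrt N\,\frac{r}{1-r}=\frac18.
\]

\paragraph{Step 2: building the chain.} Let $v_0=\one$ and $q_0=\one/n$. On receiving $(\mu_j,\nu_j)$, apply Lemma~\ref{lem:sign}(ii) twice.
\begin{itemize}
\item Using the uniform distribution on $I_j$, choose $u_j$ supported on $I_j$ and orthogonal to $\one,\mu_1,\dots,\mu_j$. The lemma applies because $\sqrt{(N+1)/|I_j|}\le\delta$.
\item Using the distribution $q_{j-1}$, choose $v_j$ orthogonal to $\nu_1,\dots,\nu_j$, to $q_{j-1}\odot v_l$ for $0\le l<j$, and to $q_{j-1}\odot q_{j-1}$. Then set $q_j=\mathsf{softmax}(\sum_{l=1}^j\phi_lv_l)$.
\end{itemize}
The second application has at most $3N$ equations, so it is justified if $\norm{q_{j-1}}_2^2\le3/n$. We verify this by induction. We have $q_j=q_{j-1}\odot e^{\phi_jv_j}/Z_j$, where the normalizer satisfies $Z_j\ge1$ by Jensen's inequality. Using $e^z\le1+z+z^2$ for $|z|\le1$ and the last constraint on $v_j$, we get $\norm{q_j}_2^2\le(1+16\phi_j^2)\norm{q_{j-1}}_2^2$. Since $\sum_j\phi_j^2\le\rho^2\le1/16$, it follows that $\norm{q_j}_2^2\le e/n$.

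Define
\[
A=\sum_{j=1}^Nu_j\,(c_jv_{j-1}-c_j'v_j)^\top.
\]
The vectors $u_j$ have disjoint supports, so $\norm A_\infty\le4\max_j(c_j+c_j')\le1$. The terms with index $l>j$ contribute neither to $A\nu_j$ nor to $A^\top\mu_j$. Hence the adversary can answer query $j$ correctly using only the first $j$ terms.

\paragraph{Step 3: locating the QRE.} Let $\mu^\circ=\mathsf{softmax}(\sum_j\theta_ju_j)$, $\nu^\circ=q_N$ and $\zeta^\circ=(\mu^\circ,\nu^\circ)$. Lemma~\ref{lem:sign}(ii) gives
\[
\ip{u_j,\mu^\circ}=\frac{p_j\big(\sinh\theta_j+O(\rho^2\delta)\big)}{\sum_lp_l\big(\cosh\theta_l+O(\rho^2\delta)\big)}=x_j+O(\rho^2\delta).
\]
It also gives $|Z_j-\cosh\phi_j|\le2\phi_j^2\delta$, and hence
\[
\norm{q_j-q_{j-1}\odot(\one+y_jv_j)}_1\le4\phi_j^2\delta.
\]
By the constraints on $v_j$, it follows that $|\ip{v_j,q_j}-y_j|\le8\phi_j^2\delta$, and that $|\ip{v_l,q_j-q_{j-1}}|\le8\phi_j^2\delta$ for $l<j$. Summing these errors yields $|\ip{v_j,\nu^\circ}-y_j|\le8\rho^2\delta$ for all $j$.

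Substituting into the definition of $A$ and using \eqref{eq:balance}, we obtain, entrywise,
\[
A\nu^\circ=\tau\sum_{j=1}^N\theta_ju_j+O(\rho^2\delta),\qquad
A^\top\mu^\circ=c_1x_1\one-\tau\sum_{j=1}^N\phi_jv_j+O(N\rho^2\delta).
\]
Thus $F_A(\zeta^\circ)+\tau\log\zeta^\circ$ is constant on each block, up to an entrywise error of $O(N\rho^2\delta)$. By \eqref{eq:monotone} and Pinsker's inequality,
\[
\frac\tau2\norm{\zeta^\circ-\best\zeta}_1^2\le O(N\rho^2\delta)\,\norm{\zeta^\circ-\best\zeta}_1.
\]
Hence $\norm{\zeta^\circ-\best\zeta}_1=O(\kappa N\delta\rho^2)$.

\paragraph{Step 4: the unseen end of the chain.} Let $u=\sum_{j>T}u_j$. Then $\norm u_\infty\le2$ and $\ip{u,\mu^\out}=0$. Since $\theta_j\ge\rho r^{2N}=4\rho^2$ for every $j$,
\[
\ip{u,\best\mu}\ge\sum_{j>T}x_j-O(\kappa N\delta\rho^2)\ge\Big(\frac23-O(\kappa N\delta)\Big)\rho^2.
\]
We have $\kappa N\delta=12\kappa T^2/\sqrt n\le12/\sqrt{C_1}$, so the right-hand side is at least $\rho^2/2$ when $C_1$ is large. Therefore $\norm{\mu^\out-\best\mu}_1\ge\rho^2/4=r^{8T}/64$, which proves the claim for large $C_1$. \qed

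\section{Proof of auxiliary lemmas}
\label{app:aux}

\subsection{Proof of Lemma~\ref{lem:basic}}

Taylor's formula with integral remainder gives
\[
D_w(x,y)=\sum_i(x_i-y_i)^2\int_0^1\frac{1-z}{(1-z)y_i+zx_i+w_i}\,\mathrm dz.
\]
The same formula with $w=0$ represents $\KL xy$, so $D_w(x,y)\le\KL xy$. If $w'\ge e^{-\sigma}w$, each denominator for $w'$ is at least $e^{-\sigma}$ times the one for $w$. This proves the last claim.

Summing the inequality $p\log(p/q)-p+q\ge(\sqrt p-\sqrt q)^2$ gives $D_w\ge h_w^2$. Summing $(\sqrt p-\sqrt q)^2\le|p-q|$ gives $h_w^2\le\norm{x-y}_1\le4$. Finally, $\norm{\sqrt{x+w}+\sqrt{y+w}}_2\le2\sqrt{32}$, so the Cauchy--Schwarz inequality gives $\norm{x-y}_1^2\le128h_w^2$. \qed

\subsection{Proof of Lemma~\ref{lem:step}}

Write $D=D_w$, $g=F_A(\bar\zeta)+\tau\log\bar\zeta$ and $e=F_{A-B}(\bar\zeta-\zeta)$. Then
\[
g-e=F_A(\zeta)+F_B(\bar\zeta-\zeta)+\tau\log\bar\zeta.
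\]
Test the first-order condition of \eqref{eq:model} at $\zeta^+$, and the first-order condition defining $\zeta^+$ at $u$. By the three-point identity for Bregman divergences, these read
\begin{align*}
\eta\ip{g-e,\bar\zeta-\zeta^+}&\le D(\zeta^+,\zeta)-D(\zeta^+,\bar\zeta)-D(\bar\zeta,\zeta),\\
\eta\ip{g,\zeta^+-u}&\le D(u,\zeta)-D(\zeta^+,\zeta)+\alpha D(u,\bar\zeta)-\alpha D(\zeta^+,\bar\zeta)-(1+\alpha)D(u,\zeta^+).
\end{align*}
Adding these two inequalities and the acceptance test, and dropping the term $-\alpha D(\zeta^+,\bar\zeta)$, proves \eqref{eq:step}.

Now take $u=\best\zeta$. By \eqref{eq:monotone}, the left-hand side of \eqref{eq:step} is at least $2\alpha\KL{\best\zeta}{\bar\zeta}$. By Lemma~\ref{lem:basic}, $D(\best\zeta,\bar\zeta)\le\KL{\best\zeta}{\bar\zeta}$. This proves \eqref{eq:contract}. \qed

\subsection{Proof of Lemma~\ref{lem:model}}

Let $z=\sqrt{\zeta+w}$, $\bar z=\sqrt{\bar\zeta+w}$ and $z^+=\sqrt{\zeta^++w}$. Each block of each of these vectors has Euclidean norm $4$. Put
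\[
d=\bar z-z,\qquad d'=z^+-\bar z,\qquad p=\bar z+z,\qquad p'=z^++\bar z,
\]
and let $h=\norm d_2$ and $h'=\norm{d'}_2$. Then $\bar\zeta-\zeta=d\odot p$ and $\zeta^+-\bar\zeta=d'\odot p'$. By Lemma~\ref{lem:basic}, the iteration is accepted whenever the left-hand side of the test is at most $h^2/2+h'^2$.

Let $E$ be any matrix with $\norm E_\infty\le2$. Expanding $F_E$ and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:bilinear}
|\ip{F_E(\bar\zeta-\zeta),\bar\zeta-\zeta^+}|\le Q\big(\norm{d_\mu}_2\norm{d'_\nu}_2+\norm{d'_\mu}_2\norm{d_\nu}_2\big)\le Qhh',
\end{equation}
where $Q$ is the larger of the Frobenius norms of $E\odot(p_\mu p_\nu'^\top)$ and $E\odot(p'_\mu p_\nu^\top)$. The blocks of $p$ and $p'$ have norm at most $8$, so $Q\le128$.

For a sharper bound, note that $p-2z=d$ and $p'-2z=2d+d'$. Hence
\[
\norm{p_\mu p_\nu'^\top-4z_\mu z_\nu^\top}_{\mathrm F}\le\norm{p_\mu-2z_\mu}_2\norm{p'_\nu}_2+\norm{2z_\mu}_2\norm{p'_\nu-2z_\nu}_2\le24h+8h',
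\]
and the same bound holds for $p'_\mu p_\nu^\top$. Since $\zeta\le w$, we have $z\le\sqrt{2w}$, and so $\norm{E\odot(4z_\mu z_\nu^\top)}_{\mathrm F}\le8\norm E_w$. Altogether,
\begin{equation}\label{eq:Q}
Q\le\min\big\{128,\ 8\norm E_w+48h+16h'\big\}.
\end{equation}

Suppose that $\lambda=1/256$. The constraint defining $\eta_t$ is then $h_w\le2$, which always holds, so $\eta=\lambda$. Taking $E=A-B$ in \eqref{eq:bilinear} bounds the left-hand side of the test by $hh'/2$. The iteration is therefore full.

Suppose next that the iteration is rejected, and take $E=B^{(t+1)}-B^{(t)}$. The constraints of the model update give $\norm E_\infty\le2$ and $F_E(\bar\zeta-\zeta)=F_{A-B}(\bar\zeta-\zeta)$. Recall that $\eta\le\lambda$ and $\eta h\le1/128$. If $\norm E_w\le1/(16\lambda)$, then \eqref{eq:bilinear} and \eqref{eq:Q} bound the left-hand side of the test by
\[
\Big(\frac12+\frac{48}{128}\Big)hh'+\frac{h'^2}8\le\frac{h^2}2+h'^2.
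\]
This contradicts the rejection. \qed

\subsection{Proof of Lemma~\ref{lem:shift}}

On one block, the sum in \eqref{eq:potential} equals
\[
\sum_{i:\,u_i>0}u_i\log(1+w_i/u_i)+\sum_iw_i\log(1+u_i/w_i).
\]
Both terms are nonnegative. The first is at most $\log16$ by Jensen's inequality, and the second is at most $1$. Since $2(1+\log16)<8$, the first claim follows.

For the second claim, rewrite the potential as
\[
\Psi(u;\zeta,w)=8+\sum_i\big[u_i\log u_i+w_i\log w_i-(u_i+w_i)\log(\zeta_i+w_i)\big],
\]
which is defined for every positive vector $w$. Let $g(x)=\log(1+x)-x/(1+x)$. Then
\[
\frac{\partial\Psi}{\partial w_i}=-g(\zeta_i/w_i)-\frac{u_i}{\zeta_i+w_i}.
\]
For $x\ge0$ we have $0\le g'(x)=x/(1+x)^2\le1/4$. Hence $g(x)\le x/4$, and $g(x)\ge\log2-1/2>1/6$ for $x\ge1$.

Consider one block with scaling factor $\theta$, and let $\sigma=\log(1/\theta)$. The new block sums to $15$ and to at most $15\theta+1$, so $\theta\ge14/15$. We reach the new block in two moves.
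\begin{itemize}
\item Scale the block by $e^{-z}$ as $z$ runs from $0$ to $\sigma$. Writing $w$ for the current value, the derivative of $\Psi$ in $z$ is
\[
\sum_i\Big(w_i\,g(\zeta_i/w_i)+\frac{u_iw_i}{\zeta_i+w_i}\Big)\le\frac14+1.
\]
So $\Psi$ increases by at most $5\sigma/4$.
\item Raise each coordinate that now lies below $\zeta_i$ up to $\zeta_i$. Along the way $\partial\Psi/\partial w_i\le-1/6$. The total mass added is $15(1-\theta)\ge15\theta\sigma\ge14\sigma$. So $\Psi$ decreases by at least $7\sigma/3$.
\end{itemize}
The net decrease is at least $\sigma$. Adding the two blocks completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:budget}}

By Lemma~\ref{lem:model}, $\lambda_t$ never falls below $\lambda_0$. It doubles in full iterations and halves in all others, so at least half of the first $t$ iterations are full.

\paragraph{Accepted iterations.} Write $\Psi_t=\Psi_t(\zeta^\star)$. In an accepted iteration,
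\[
D_w(\zeta^\star,\zeta^+)\le D_w(\zeta^\star,\zeta)-\tfrac12D_w(\bar\zeta,\zeta).
\]
For $\tau>0$ this follows from \eqref{eq:contract}. For $\tau=0$ it follows from \eqref{eq:step}, because $\ip{F_A(\bar\zeta),\bar\zeta-\zeta^\star}\ge0$ when $\zeta^\star$ is an NE. Lemmas~\ref{lem:basic} and~\ref{lem:shift} then give
\[
\Psi_{t+1}\le\Psi_t-\sigma_t-\tfrac12h_{w^{(t)}}(\bar\zeta^{(t)},\zeta^{(t)})^2.
\]
The potential is nonnegative and unchanged by rejections. Summing and using \eqref{eq:short}, we obtain
\begin{equation}\label{eq:acc}
\sum_{t\ge t_0}\sigma_t\le\Psi_{t_0},\qquad
\sum_{t\ge t_0,\ t\text{ accepted but not full}}\lambda_t^{-2}\le2^{15}\Psi_{t_0}.
\end{equation}

\paragraph{Rejected iterations.} Let $\Phi_t=\norm{A-B^{(t)}}^2_{w^{(t)}}$, so that $0\le\Phi_t\le4\cdot15^2=900$. A rejection projects $B^{(t)}$ onto a closed convex set containing $A$. The Pythagorean inequality and Lemma~\ref{lem:model} therefore give $\Phi_{t+1}\le\Phi_t-\lambda_t^{-2}/256$.

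In an accepted iteration, the model is unchanged and each weight $w_{\mu,i}w_{\nu,j}$ is replaced by $e^{-\sigma_t}w_{\mu,i}w_{\nu,j}$ plus a nonnegative increment. The weights sum to $225$ both before and after, so the increments sum to $225(1-e^{-\sigma_t})$. Hence $\Phi_{t+1}\le\Phi_t+900\sigma_t$. Summing and using \eqref{eq:acc} yields
\begin{equation}\label{eq:rej}
\sum_{t\ge t_0,\ t\text{ rejected}}\lambda_t^{-2}\le256\cdot900\,(1+\Psi_{t_0}).
\end{equation}

\paragraph{Full iterations.} The positive quantity $\lambda_t^{-2}$ is at most $2^{16}$. It decreases by $\frac34\lambda_t^{-2}$ in a full iteration and increases by $3\lambda_t^{-2}$ in any other. Telescoping, and then using \eqref{eq:acc} and \eqref{eq:rej}, gives
\[
\sum_{t\ge t_0,\ t\text{ full}}\lambda_t^{-2}\le\frac43\,2^{16}+4\sum_{t\ge t_0,\ t\text{ not full}}\lambda_t^{-2}\le2^{22}(1+\Psi_{t_0}).
\]
Since $\eta_t=\lambda_t$ in full iterations, the proof is complete. \qed

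\subsection{Proof of Lemma~\ref{lem:sign}}

The solutions in $[-1,1]^I$ form a polytope, which is nonempty because it contains zero. Let $v^0$ be a vertex. If more than $d$ of its entries were in $(-1,1)$, some nonzero solution would be supported on those entries. We could then move $v^0$ in both directions along this solution, which is impossible at a vertex. This proves (i).

For (ii), the entries of $v^0$ in $(-1,1)$ have $p$-mass at most $\sqrt d\,\norm p_2\le\delta$. Hence $\beta:=\ip{p,v^0\odot v^0}\in[1/2,1]$. The solution $v=v^0/\sqrt\beta$ satisfies $\norm v_\infty\le2$ and $\ip{p,v\odot v}=1$. Moreover, $v_i^2\ge1$ outside a set of mass at most $\delta$, so
\[
\sum_ip_i|v_i^2-1|=2\sum_ip_i\max\{1-v_i^2,0\}\le2\delta.
\]
The function $z\mapsto\cosh\theta+z\sinh\theta$ interpolates $e^{\theta z}$ at $z=\pm1$. For $|z|\le2$ and $0\le\theta\le1/4$, the interpolation error is at most $\frac12\theta^2e^{1/2}|z^2-1|\le\theta^2|z^2-1|$. Averaging this bound under $p$ completes the proof. \qed

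\end{document}
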